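\documentclass[10pt]{article}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Fact}[Theorem]{Fact}
\newtheorem{LetterTheorem}{Theorem}
\renewcommand{\theLetterTheorem}{\Alph{LetterTheorem}}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Notation}[Theorem]{Notation}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\arabic{enumi})}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cu}{C^*_u}
\newcommand{\Cql}{C^*_{ql}}
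\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\newcommand{\claim}{\medskip\noindent\textbf{Claim: }}

\title{Quasi-Local Operators and $\sigma$-Compact Groupoids,\\
with Applications to Property A}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a metric space $X$ with bounded geometry has property A if and only if every
quasi-local operator on $\ell^2(X)$ belongs to the uniform Roe algebra. This settles the converse
of a theorem of \v{S}pakula and Zhang. We obtain it from a stronger statement: in the absence of
property A, the quasi-local algebra embeds into no quotient of the twisted $C^*$-algebra of a
$\sigma$-compact groupoid with Haar system. The obstruction is found by approximating such a
groupoid by second countable groupoids along Haar system preserving maps. The operators which
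violate it are built from a non-compact ghost and random signs. As an application, we characterize
exactness of countable groups in terms of quasi-locality.
\end{abstract}

\section{Introduction}

The large scale geometry of a metric space $X$ with bounded geometry is recorded by two
$C^*$-algebras of operators on $\ell^2(X)$. The uniform Roe algebra $\Cu(X)$ is the closure of the
operators of finite propagation. It is the reduced $C^*$-algebra of a $\sigma$-compact groupoid,
constructed by G.~Skandalis, J.~L.~Tu and G.~Yu in \cite{STY}. The quasi-local algebra
$\Cql(X)\supset\Cu(X)$ consists of those $T$ for which $\|\chi_BT\chi_C\|$ is uniformly small when
the sets $B$ and $C$ are far apart. This condition is much easier to verify, and J.~Roe asked
whether it is equivalent to membership in $\Cu(X)$ (see \cite{Roe96}). For $X=\ZZ^n$ the
equivalence goes back to B.~Lange and V.~Rabinovich \cite{LR}. J.~\v{S}pakula and A.~Tikuisis
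proved it in \cite{ST} for spaces of straight finite decomposition complexity, and J.~\v{S}pakula
and J.~Zhang proved it in \cite{SZ} for all spaces with Yu's property A.

The question left by \cite{SZ} is whether property A is also necessary. K.~Li, P.~Nowak,
J.~\v{S}pakula and J.~Zhang showed in \cite{LNSZ} that it is equivalent to nuclearity of $\Cql(X)$.
In \cite{Ozawa}, N.~Ozawa gave the first examples with $\Cu(X)\neq\Cql(X)$, namely the spaces which
contain a sequence of expanders; see \cite{Braga,LZZ} for further comparisons of the two algebras.
Very recently, B.~Fu, K.~Li and J.~Zhang proved in \cite{FLZ} that property A is necessary in the
non-uniform version of the problem, which concerns locally compact operators on
$\ell^2(X;\mathcal H)$ with $\mathcal H$ infinite dimensional. To our knowledge, the problem on
$\ell^2(X)$ itself has remained open.

We solve it here by determining when $\Cql(X)$ can be accommodated by any $\sigma$-compact groupoid
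at all. Write $\omega_T(r)$ for the supremum of $\|\chi_BT\chi_C\|$ over sets $B,C$ which are more
than $r$ apart. The proof of the following theorem is completed in Section~\ref{sec.A}.

\begin{LetterTheorem}\label{thmA}
For a metric space $X$ with bounded geometry, the following are equivalent:
\begin{enumerate}
\item $X$ has property A.
\item $\Cu(X)=\Cql(X)$.
\item $\Cql(X)$ is isomorphic to a $C^*$-subalgebra of a quotient of $C^*(G,\sigma)$, for some
locally compact, Hausdorff, $\sigma$-compact groupoid $G$ with Haar system and $2$-cocycle $\sigma$.
\end{enumerate}
If these conditions fail, then there are an operator $T\notin\Cu(X)$ and constants $c_1,c_2>0$ such
that
\begin{equation}\label{eq.rate}
\omega_T(r)\le c_1\exp\left(-\frac{c_2\,r}{\log^2(2+r)}\right)\qquad\text{for all } r\ge0.
\end{equation}
\end{LetterTheorem}

Our approach to (3) rests on an idea of K.~Austin and M.~C.~Georgescu. They show in \cite{AG} that a
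$\sigma$-compact groupoid is an inverse limit of second countable groupoids, and they use this to
carry theorems over from the second countable case. The feature that matters for us is that their
quotient maps preserve the Haar systems. An estimate proved in each second countable quotient
therefore comes with a constant which does not depend on the quotient. In this way
$C^*(G,\sigma)$ inherits the following property of separable $C^*$-algebras, as we show in
Section~\ref{sec.B}. Throughout, $\tr$ is the normalized trace on the matrix algebra $M_k$.

\begin{LetterTheorem}\label{thmB}
Let $G$ be a locally compact, Hausdorff, $\sigma$-compact groupoid with Haar system and $2$-cocycle
$\sigma$, and let $\mathcal A$ be a $C^*$-subalgebra of a quotient of $C^*(G,\sigma)$. For every
sequence of completely positive contractions $\varphi_k:\mathcal A\to M_k$, there are unitaries
$u_k\in M_k$ such that
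\[
\lim_{k\to\infty}\tr\big(u_k^*\varphi_k(a)\big)=0\qquad\text{for all } a\in\mathcal A.
\]
\end{LetterTheorem}

Theorem~\ref{thmB} extends Ozawa's theorem that $\prod_kM_k$ embeds into no uniform Roe algebra, and
the averaging over a finite set of unitaries in its proof is taken from \cite{Ozawa}.

The reader should also compare the other half of our argument with \cite{Ozawa}. There, expansion is
used to embed $\prod_kM_k$ into $\Cql(X)$ along random subspaces. We have no expansion at our
disposal, only a non-compact ghost $h\in\Cu(X)$, which exists by a theorem of J.~Roe and R.~Willett
\cite{RW}. However, Theorem~\ref{thmB} allows us to give up multiplicativity, and we use completely
positive maps which are essentially
\[
M_k\ni u\longmapsto\sum_{i,j}u_{ij}\,\eps_i\,h^2\,\eps_j ,
\]
where $\eps_1,\dots,\eps_k$ are random sign functions on a finite subset of $X$. The difficulty is to
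make these operators quasi-local uniformly in $k$, since the sets $B$ and $C$ may depend on the
signs. We treat all $B$ and $C$ at once by means of a single nonlinear fourth moment inequality.
This inequality is first proved for vectors which are spread over a fixed proportion of the finite
set. It is then extended to all vectors, after a small part of the set has been deleted.

Theorem~\ref{thmA} implies the non-uniform result of \cite{FLZ} quoted above. This is explained in
Section~\ref{sec.applications}, along with the following application.

\begin{Theorem}\label{thm.groups}
A countable group $\Gamma$ is exact if and only if every quasi-local operator on $\ell^2(\Gamma)$
belongs to $\ell^\infty(\Gamma)\rtimes_r\Gamma$.
\end{Theorem}

\section{Preliminaries on Groupoids and Uniform Roe Algebras}

All groupoids are locally compact and Hausdorff; our general reference is \cite{Renault80}. We write
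$s$ and $t$ for the source and target maps, $G^{(0)}$ for the object space, $G^{(2)}$ for the set of
composable pairs, and $G^x=t^{-1}(x)$. All $2$-cocycles $\sigma:G^{(2)}\to\TT$ are continuous and
normalized. An \textbf{exhaustion} of a locally compact, $\sigma$-compact space is an increasing
sequence $(K_n)_{n\ge1}$ of compact sets whose interiors cover the space.

\begin{Definition}
A \textbf{Haar system} on $G$ is a family $\{\mu^x:x\in G^{(0)}\}$ of Radon measures with
$\supp\mu^x=G^x$ such that, for each $f\in C_c(G)$, the integral $\int f\,d\mu^x$ is continuous in
$x$ and $\int f(gg')\,d\mu^{s(g)}(g')=\int f\,d\mu^{t(g)}$ for all $g\in G$.
\end{Definition}

The twisted convolution algebra $C_c(G,\sigma)$ has the operations
\[
(f_1*f_2)(g)=\int f_1(gg')f_2(g'^{-1})\sigma(gg',g'^{-1})\,d\mu^{s(g)}(g'),\qquad
f^*(g)=\overline{f(g^{-1})\sigma(g,g^{-1})},
\]
and the norm
\[
\|f\|_I=\sup_{x\in G^{(0)}}\max\left\{\int|f(g)|\,d\mu^x(g),\ \int|f(g^{-1})|\,d\mu^x(g)\right\}.
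\]
Its enveloping $C^*$-algebra with respect to the $I$-norm bounded $*$-representations is
$C^*(G,\sigma)$. The reduced $C^*$-algebra is a quotient of $C^*(G,\sigma)$.

\begin{Notation}
For a compact set $K\subset G$ we put $m(K)=\sup_x\mu^x(K\cup K^{-1})$. This is finite, since the
characteristic function of $K\cup K^{-1}$ is dominated by an element of $C_c(G)$. If
$\supp f\subset K$, then $\|f\|_I\le m(K)\|f\|_\infty$.
\end{Notation}

The result that we will import from the second countable case is J.~Renault's disintegration theorem.

\begin{Theorem}[{\cite[Section 4]{Renault87}}]\label{thm.disintegration}
Let $H$ be a second countable groupoid with Haar system $\{\nu^y\}$ and $2$-cocycle $\sigma_H$, and
let $\pi$ be a nondegenerate representation of $C^*(H,\sigma_H)$ on a separable Hilbert space. Up to
unitary equivalence, $\pi$ acts on a direct integral $\int^\oplus\mathcal H_y\,d\lambda(y)$ over
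$H^{(0)}$ by
\[
\langle\pi(f)\xi,\xi'\rangle=\int_Hf(g)\,\big\langle U_g\,\xi(s(g)),\xi'(t(g))\big\rangle\,
\Delta(g)^{-1/2}\,d\tilde\lambda(g).
\]
Here the $U_g:\mathcal H_{s(g)}\to\mathcal H_{t(g)}$ form a measurable field of unitaries, the measure
$\tilde\lambda=\int\nu^y\,d\lambda(y)$ is equivalent to its image under inversion, and this image is
$\Delta^{-1}\tilde\lambda$.
\end{Theorem}

From now on, $X$ is a metric space with \textbf{bounded geometry}. This means that for each $r\ge0$
the supremum $N(r)$ of the cardinalities of the closed $r$-balls is finite. We write $|z|$ for the
Euclidean norm of $z\in\CC^k$. For $\xi\in\ell^2(X;\CC^k)=\ell^2(X)\otimes\CC^k$ we write $\|\xi\|$
for the Hilbert space norm and $\|\xi\|_\infty=\sup_x|\xi(x)|$. An operator $T$ on $\ell^2(X)$ acts on
$\ell^2(X;\CC^k)$ as $T\otimes1$, and we keep the symbol $T$ for this action. Multiplication by the
characteristic function of $B\subset X$ is denoted by $\chi_B$. Functions and operators defined over
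a subset of $X$ are extended by zero.

\begin{Definition}
Sets $B,C\subset X$ are \textbf{$r$-apart} if $d(x,y)>r$ for all $x\in B$ and $y\in C$. For a bounded
operator $T:\ell^2(X;\CC^k)\to\ell^2(X;\CC^l)$, let
\[
\omega_T(r)=\sup\{\|\chi_BT\chi_C\|: B\text{ and }C\text{ are $r$-apart}\}.
\]
We say that $T$ has \textbf{propagation at most $r$} if $\omega_T(r)=0$, and that $T$ is
\textbf{quasi-local} if $\omega_T(r)\to0$ as $r\to\infty$. The closure of the finite propagation
operators on $\ell^2(X)$ is $\Cu(X)$, and the $C^*$-algebra of all quasi-local operators on
$\ell^2(X)$ is $\Cql(X)$.
\end{Definition}

\begin{Definition}
The space $X$ has \textbf{property A} if for all $r,\delta>0$ there are $r'>0$ and unit vectors
$\xi_x\in\ell^2(X)$, each supported in the $r'$-ball about $x$, with $\|\xi_x-\xi_y\|<\delta$ whenever
$d(x,y)\le r$. An operator $T\in\Cu(X)$ is a \textbf{ghost} if the function
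$(x,y)\mapsto\langle T\delta_y,\delta_x\rangle$ vanishes at infinity on $X\times X$.
\end{Definition}

The ghosts form a closed ideal of $\Cu(X)$. We will use three known results.

\begin{Fact}\label{fact.known}
Let $X$ be a metric space with bounded geometry.
\begin{enumerate}
\item $\Cu(X)$ is isomorphic to the reduced $C^*$-algebra of a $\sigma$-compact \'etale groupoid,
the coarse groupoid of $X$ (\cite{STY}; see also \cite[Chapter 10]{Roe03}).
\item If $X$ has property A, then $\Cu(X)=\Cql(X)$ (\cite{SZ}).
\item If $X$ does not have property A, then $\Cu(X)$ contains a non-compact ghost (\cite{RW}).
\end{enumerate}
\end{Fact}

\section{Passing to Second Countable Quotients and Estimating Norms}

In this section, $G$ is a $\sigma$-compact groupoid with Haar system $\{\mu^x\}$ and $2$-cocycle
$\sigma$. Our goal is a bound for convolution by a matrix valued function which is independent of
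the size of the matrices.

\begin{Definition}[\cite{AG}]
Let $H$ be a groupoid with Haar system $\{\nu^y\}$ and $2$-cocycle $\sigma_H$. A proper continuous
morphism $q:G\to H$ is \textbf{Haar system preserving} if $q_*\mu^x=\nu^{q(x)}$ for all
$x\in G^{(0)}$, and \textbf{cocycle preserving} if $\sigma=\sigma_H\circ(q\times q)$.
\end{Definition}

If $q$ has both properties and is surjective, then a change of variables shows that the pullback
$q^*:C_c(H,\sigma_H)\to C_c(G,\sigma)$ is a $*$-homomorphism which preserves the $I$-norm. The next
proposition is the part of \cite[Theorem B]{AG} that we need. We include a proof, in which countable
families of functions take the place of the normal sequences of covers used in \cite{AG}.

\begin{Proposition}[Austin--Georgescu]\label{prop.quotient}
Let $f_1,\dots,f_l\in C_c(G)$. There are a second countable groupoid $H$ with Haar system and
$2$-cocycle, and a surjective, Haar system preserving and cocycle preserving morphism $q:G\to H$,
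such that every $f_i$ lies in $q^*(C_c(H))$.
\end{Proposition}

\begin{proof}
Given $\mathcal F\subset C_c(G)$, write $g\sim g'$ if $f(g)=f(g')$ for all $f\in\mathcal F$. Say that
$\mathcal F$ determines a function, defined on a closed subset of $G$ or of $G\times G$, if the
function takes equal values at points whose coordinates are equivalent. Every continuous function of
this kind is determined by a countable family, by the Stone--Weierstrass theorem applied on each
member of an exhaustion of its domain.

Fix an exhaustion $(K_n)$ of $G$ and functions $e_n\in C_c(G)$ equal to $1$ on $K_n$. By enlarging
countably many times, we find a countable $\mathcal F$ which contains the $f_i$ and the $e_n$, is a
$*$-algebra over $\mathbb Q(i)$ for the pointwise operations, and determines $\sigma$ as well as the
functions
\[
g\mapsto f(g^{-1}),\qquad g\mapsto f(t(g)),\qquad(g,g')\mapsto f(gg'),\qquad
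x\mapsto\int f\,d\mu^x\qquad(f\in\mathcal F).
\]
Let $H$ be the spectrum of the closure of $\mathcal F$ in $C_0(G)$. It is locally compact, Hausdorff
and second countable. Evaluation gives a proper continuous surjection $q:G\to H$ whose fibers are the
equivalence classes, and the $f_i$ are pullbacks of elements of $C_c(H)$.

If $f\in C_c(H)$, then $f\circ q$ is supported in some $K_n$, and so it is a uniform limit of elements
of $e_n\mathcal F$. Hence the measure $q_*\mu^x$ depends only on $q(x)$; call it $\nu^{q(x)}$. Its
support is $q(G^x)$, so this set also depends only on $q(x)$. It follows that whenever
$s(g)\sim t(g')$ there is $g''\sim g'$ with $t(g'')=s(g)$.

By the choice of $\mathcal F$, the inversion, source and target maps descend to $H$, with
$H^{(0)}=q(G^{(0)})$. By the previous paragraph, composable pairs and triples in $H$ lift to composable
pairs and triples in $G$. Thus the multiplication and the cocycle descend too, and they satisfy the
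required identities. The maps $G\to H$, $G^{(0)}\to H^{(0)}$ and $G^{(2)}\to H^{(2)}$ are proper
surjections of locally compact Hausdorff spaces, and hence quotient maps. This gives the continuity
of the groupoid operations, of the cocycle, and of the family $\{\nu^y\}$. Finally,
$\supp\nu^{q(x)}=q(G^x)=H^{q(x)}$, and left invariance is inherited from $\{\mu^x\}$.
\end{proof}

\begin{Proposition}\label{prop.matrix}
Let $\pi$ be a representation of $C^*(G,\sigma)$, let $f_1,\dots,f_l\in C_c(G)$ be supported in a
compact set $K$, and let $w_1,\dots,w_l\in M_k$. Then
\[
\Big\|\sum_i\pi(f_i)\otimes w_i\Big\|\le m(K)\,\sup_{g\in G}\Big\|\sum_if_i(g)w_i\Big\|.
\]
\end{Proposition}

\begin{proof}
Take $q:G\to H$ as in Proposition~\ref{prop.quotient}, write $f_i=q^*f_i'$, and define $F\in C_c(H)$
by $F(g)=\|\sum_if_i'(g)w_i\|$. The map $\pi\circ q^*$ extends to a representation of the separable
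algebra $C^*(H,\sigma_H)$. It is therefore the direct sum of a zero representation and of
nondegenerate representations on separable Hilbert spaces. Let $\pi'$ be one of the latter, in the
form given by Theorem~\ref{thm.disintegration}. For
$\xi,\xi'\in\int^\oplus(\mathcal H_y\otimes\CC^k)\,d\lambda(y)$ we have
\begin{align*}
\Big|\Big\langle\sum_i(\pi'(f_i')\otimes w_i)\xi,\xi'\Big\rangle\Big|
&\le\int F(g)\,\|\xi(s(g))\|\,\|\xi'(t(g))\|\,\Delta(g)^{-1/2}\,d\tilde\lambda(g)\\
&\le\Big(\int F(g^{-1})\|\xi(t(g))\|^2\,d\tilde\lambda(g)\Big)^{1/2}
\Big(\int F(g)\|\xi'(t(g))\|^2\,d\tilde\lambda(g)\Big)^{1/2}\\
&\le\|F\|_I\,\|\xi\|\,\|\xi'\|.
\end{align*}
The second line uses the Cauchy--Schwarz inequality and the substitution $g\mapsto g^{-1}$. Hence
$\|\sum_i\pi(f_i)\otimes w_i\|\le\|F\|_I$. Since $q$ is surjective and Haar system preserving,
$\|F\|_I=\|q^*F\|_I$. Since $q^*F$ is supported in $K$, this is at most $m(K)\|q^*F\|_\infty$.
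\end{proof}

\begin{Remark}
For an \'etale groupoid, such as the coarse groupoid, an estimate of this kind also follows from
covering $K$ by finitely many bisections; this corresponds to the argument in \cite{Ozawa}. The
approximation is our means of reaching arbitrary Haar systems and cocycles. For a different way of
avoiding second countability in the disintegration theorem, see \cite{BHM}.
\end{Remark}

\section{Maps to Matrix Algebras: Proof of Theorem B}\label{sec.B}

It is convenient to name the conclusion of Theorem~\ref{thmB}.

\begin{Definition}
A $C^*$-algebra $\mathcal A$ is \textbf{matricially small} if, for every sequence of completely
positive contractions $\varphi_k:\mathcal A\to M_k$ $(k\ge1)$, there are unitaries $u_k\in M_k$ with
$\tr(u_k^*\varphi_k(a))\to0$ for all $a\in\mathcal A$.
\end{Definition}

For each $k$, fix a set $\mathcal W_k$ of $k^2$ unitaries which is an orthonormal basis of $M_k$ for
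the inner product given by $\tr$. For instance, take the products of a power of the cyclic shift with
a power of the diagonal matrix of $k$-th roots of unity. Write $\bar u$ for the entrywise conjugate of
$u$. The operator norm is at most the Hilbert--Schmidt norm, so for scalars $|z_u|\le1$ we have
\begin{equation}\label{eq.weyl}
\Big\|\frac1{k^2}\sum_{u\in\mathcal W_k}z_u\bar u\Big\|
\le\frac1{k^2}\Big(k\sum_{u\in\mathcal W_k}|z_u|^2\Big)^{1/2}\le\frac1{\sqrt k}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Matricial smallness passes to quotients, by composing with the quotient map. It passes to
$C^*$-subalgebras by Arveson's extension theorem (see \cite[Sections 1.6 and 2.2]{BO}). So we may
assume that $\mathcal A=C^*(G,\sigma)$. Let $(K_n)$ be an exhaustion of $G$, and for
$u\in\mathcal W_k$ put
\[
\beta_n(u)=\sup\big\{|\tr(u^*\varphi_k(f))|:f\in C_c(G),\ \supp f\subset K_n,\ \|f\|_\infty\le1\big\}.
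\]

\claim The average of $\beta_n$ over $\mathcal W_k$ is at most $m(K_n)/\sqrt k$.

By Stinespring's theorem, $\varphi_k=W^*\pi(\cdot)W$ for a representation $\pi$ and a contraction $W$.
The unit vector $v=k^{-1/2}\sum_ie_i\otimes e_i\in\CC^k\otimes\CC^k$ satisfies
$\langle(w\otimes\bar u)v,v\rangle=\tr(u^*w)$ for all $u,w\in M_k$. For each $u\in\mathcal W_k$, let
$f_u$ be any function as in the definition of $\beta_n(u)$, multiplied by a scalar of modulus one so
that $\tr(u^*\varphi_k(f_u))\ge0$. By Proposition~\ref{prop.matrix} and \eqref{eq.weyl},
\[
\frac1{k^2}\sum_u\tr(u^*\varphi_k(f_u))
=\Big\langle\Big(\frac1{k^2}\sum_u\pi(f_u)\otimes\bar u\Big)(W\otimes1)v,\,(W\otimes1)v\Big\rangle
\le\frac{m(K_n)}{\sqrt k}.
\]
Taking the supremum over the $f_u$ proves the claim.

\medskip
By the claim, the function $\sum_{n\ge1}2^{-n}(1+m(K_n))^{-1}\beta_n$ has average at most $k^{-1/2}$
on $\mathcal W_k$. Choose $u_k\in\mathcal W_k$ at which its value is at most $k^{-1/2}$. For each
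fixed $n$ we then have $\beta_n(u_k)\to0$. Thus $\tr(u_k^*\varphi_k(f))\to0$ for every $f\in C_c(G)$.
The functionals $\tr(u_k^*\varphi_k(\cdot))$ have norm at most one, so the same holds on all of
$C^*(G,\sigma)$.
\end{proof}

\begin{Example}
Every separable $C^*$-algebra is matricially small. Indeed, by Parseval's identity the average of
$|\tr(u^*w)|$ over $u\in\mathcal W_k$ is at most $\|w\|/k$, and the last paragraph of the proof can be
applied to a dense sequence. On the other hand, $\prod_kM_k$ is not matricially small, as the
coordinate maps show. Since $\prod_kM_k$ is the direct limit of its separable subalgebras, it would
not have been enough to know that $C^*(G,\sigma)$ is a direct limit of separable algebras. One needs
the constant $m(K)$ to be the same at every stage.
\end{Example}

\section{Flat Vectors and Ghosts}\label{sec.flat}

We now return to the metric space $X$. This section shows that certain inequalities for an operator
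of finite propagation, including nonlinear ones, need only be tested on vectors whose mass is evenly
spread over their support.

\begin{Definition}
Let $\Lambda>0$. A finitely supported vector $\xi\in\ell^2(X;\CC^k)$ is \textbf{$\Lambda$-flat} if
\[
\|\xi\|_\infty^2\,|\supp\xi|\le\Lambda\|\xi\|^2.
\]
\end{Definition}

The proof of the next lemma cuts a vector along the level sets of a weight. G.~Elek uses a similar
device in \cite{Elek} to pass from counting measures to general measures.

\begin{Lemma}\label{lem.testing}
Let $b$ be an operator on $\ell^2(X)$ with $\|b\|\le2$ and propagation at most $L$. For $x\in X$, let
$p_x:\CC^k\to[0,\infty)$ be a function with $p_x(z)\le k|z|$, and put
$P(\xi)=\big(\sum_xp_x(\xi(x))^2\big)^{1/2}$. Let $\Omega\subset X$, $\gamma>0$ and
$\Lambda=192\,k^2N(L)^3/\gamma^2$. If $P(b\xi)\le\gamma\|\xi\|$ for all $\Lambda$-flat
$\xi\in\ell^2(\Omega;\CC^k)$, then $P(b\xi)\le2\gamma\|\xi\|$ for all finitely supported
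$\xi\in\ell^2(\Omega;\CC^k)$.
\end{Lemma}

\begin{proof}
Let $d_L(x,y)\in\{0,1,\dots,\infty\}$ be the least number of steps of length at most $L$ needed to go
from $x$ to $y$, and put $\kappa=2N(L)$. Given a finitely supported $\xi\in\ell^2(\Omega;\CC^k)$,
define
\[
w(x)=\max_y\,\kappa^{-d_L(x,y)}|\xi(y)|^2 .
\]
Then $w(x)\ge|\xi(x)|^2$, and $w(x)\le\kappa\,w(x')$ whenever $d(x,x')\le L$. For each $y$ there are at
most $N(L)^n$ points $x$ with $d_L(x,y)=n$, and so $\sum_xw(x)\le2\|\xi\|^2$. For $j\in\ZZ$ let
\[
E_j=\{x:\kappa^j\le w(x)<\kappa^{j+1}\},\qquad D_j=E_{j-1}\cup E_j\cup E_{j+1},\qquad
\xi_j=\chi_{D_j}\xi .
\]
Every point within distance $L$ of a point of $E_j$ lies in $D_j$, so $b\xi$ and $b\xi_j$ agree on
$E_j$. Moreover, $b\xi$ vanishes wherever $w$ does. Therefore
\begin{equation}\label{eq.levels}
P(b\xi)^2\le\sum_jP(b\xi_j)^2 .
\end{equation}

A point lies in at most three of the $D_j$. Hence the terms of \eqref{eq.levels} for which $\xi_j$ is
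$\Lambda$-flat add up to at most $3\gamma^2\|\xi\|^2$. On $D_j$ we have $|\xi|^2<\kappa^{j+2}$ and
$w\ge\kappa^{j-1}$. So if $\xi_j$ is not $\Lambda$-flat, then
\[
\Lambda\|\xi_j\|^2<\|\xi_j\|_\infty^2\,|\supp\xi_j|\le\kappa^3\sum_{x\in D_j}w(x).
\]
Since $P(b\xi_j)\le2k\|\xi_j\|$, the remaining terms of \eqref{eq.levels} add up to at most
$4k^2\Lambda^{-1}\kappa^3\cdot6\|\xi\|^2=\gamma^2\|\xi\|^2$.
\end{proof}

Next we choose a convenient ghost. As in \cite{RW}, it is obtained by functional calculus. The bump
function used for the decay rate is classical (see \cite{Ingham}).

\begin{Lemma}\label{lem.ghost}
If $X$ does not have property A, then there is a ghost $h\in\Cu(X)$ such that $0\le h\le1$, the
essential norm of $h$ is $1$, and $\omega_h$ satisfies an estimate of the form \eqref{eq.rate}.
\end{Lemma}

\begin{proof}
By Fact~\ref{fact.known}(3) there is a positive ghost $h_0$ of essential norm $1$. Choose a
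self-adjoint operator $D$, of propagation at most some $L>0$, with $\|D-h_0\|<1/4$. The image of $D$
modulo the ghosts has norm less than $1/4$, while the essential spectrum of $D$ contains a point
$\lambda>3/4$. Consequently, if $f:\mathbb R\to[0,1]$ is continuous, vanishes on $[-1/4,1/4]$ and has
$f(\lambda)=1$, then $h=f(D)$ is a ghost of essential norm $1$. It remains to choose $f$.

Let $a_j=\delta/(j\log^2j)$ for $j\ge2$, where $\delta>0$ is small. The infinite convolution of the
uniform probability densities on the intervals $[-a_j,a_j]$ is a continuous nonnegative function,
supported in an interval of length $2\sum_ja_j=O(\delta)$. Its Fourier transform at an integer $n\ge1$
is $\prod_j\sin(a_jn)/(a_jn)$. Each factor has modulus at most $1$, and at most $1/2$ if $a_jn\ge2$.
For large $n$, the latter happens for at least a constant multiple of $n/\log^2(2+n)$ indices $j$.

Fix $M>\|D\|$. Translate this bump function and multiply it by a constant so that its maximum is $1$
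and is attained at $\arccos(\lambda/M)\in(0,\pi/2)$. For small $\delta$, its support lies in
$\{\theta\in(0,\pi/2):M\cos\theta>1/4\}$. Its even $2\pi$-periodic extension then has the form
\[
f(M\cos\theta)=\sum_{n\ge0}\alpha_n\cos n\theta,\qquad
|\alpha_n|\le c_1\exp\big(-c_2n/\log^2(2+n)\big),
\]
with $f$ as in the first paragraph and $c_1,c_2>0$. Thus $h=\sum_n\alpha_nQ_n(D/M)$, where $Q_n$ is
the Chebyshev polynomial given by $Q_n(\cos\theta)=\cos n\theta$. Each $Q_n(D/M)$ is a contraction of
propagation at most $nL$. Hence $\omega_h(r)\le\sum_{n>r/L}|\alpha_n|$, which gives \eqref{eq.rate}
after a change of constants.
\end{proof}

\textbf{Until the proof of Theorem~\ref{thmA}, we assume that $X$ does not have property A and we fix
$h$ as in Lemma~\ref{lem.ghost}.}

\begin{Lemma}\label{lem.pieces}
There is a constant $\Lambda_0$ with the following property. For every $\rho>0$ and every finite set
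$S\subset X$, there are a finite set $Y\subset X\setminus S$ and a unit vector $\zeta\in\ell^2(Y)$ such
that
\begin{equation}\label{eq.piece}
\langle h\zeta,\zeta\rangle\ge\frac1{16},\qquad\|\zeta\|_\infty^2\le\frac{\Lambda_0}{|Y|},\qquad
\|h\delta_x\|^2\le\rho\ \text{ for all }x\in Y.
\end{equation}
\end{Lemma}

\begin{proof}
Choose $b$ of finite propagation with $\|h-b\|\le1/8$. Let $\Lambda_0$ be the constant of
Lemma~\ref{lem.testing} for this $b$, with $k=1$, $p_x(z)=|z|$ and $\gamma=3/8$. Since $h^2$ is a
ghost, the set $\Omega=\{x\notin S:\|h\delta_x\|^2\le\rho\}$ has finite complement. The essential norm
of $b$ is at least $7/8$, so $\|b\chi_\Omega\|\ge7/8>2\gamma$. By Lemma~\ref{lem.testing}, there is a
$\Lambda_0$-flat unit vector $\zeta\in\ell^2(\Omega)$ with $\|b\zeta\|>3/8$. Then $\|h\zeta\|\ge1/4$,
and $\langle h\zeta,\zeta\rangle\ge\|h\zeta\|^2\ge1/16$ because $0\le h\le1$. Take $Y=\supp\zeta$.
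\end{proof}

\begin{Definition}
A \textbf{$\rho$-piece} is a pair $(Y,\zeta)$, consisting of a finite set $Y\subset X$ and a unit
vector $\zeta\in\ell^2(Y)$, which satisfies \eqref{eq.piece}.
\end{Definition}

For a $\rho$-piece, the positive contraction $a=\chi_Yh\chi_Y$ has norm at least $1/16$. Its
Hilbert--Schmidt norm therefore satisfies
\begin{equation}\label{eq.HS}
\frac1{256}\le\|a\|_{HS}^2=\sum_{x\in Y}\|a\delta_x\|^2\le\rho\,|Y| .
\end{equation}

\section{Construction of Quasi-Local Operators: Proof of Theorem A}\label{sec.A}

We would like to turn $\CC^k$-valued functions into scalar functions by applying $h$ and then pairing
with a vector of signs at each point. The pairing alone has norm $\sqrt k$. The following quantity
will show that, on the range of $h$, it behaves as though it were bounded independently of $k$.

\begin{Notation}
For $e\in\{\pm1\}^k$ and $z\in\CC^k$, let $e\cdot z=\sum_ie_iz_i$ and
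\[
p_e(z)=\frac{|e\cdot z|^2}{|z|},\qquad p_e(0)=0.
\]
For a finite set $Y\subset X$, a function $\eps=(\eps_1,\dots,\eps_k):Y\to\{\pm1\}^k$ and
$\xi\in\ell^2(X;\CC^k)$, let
\[
P_\eps(\xi)=\Big(\sum_{x\in Y}p_{\eps(x)}(\xi(x))^2\Big)^{1/2}.
\]
\end{Notation}

The function $p_e$ is positively homogeneous and satisfies $p_e(z)\le k|z|$. Away from $0$, its real
gradient has length at most $2\sqrt k\,|e\cdot z|/|z|+|e\cdot z|^2/|z|^2\le3k$. Hence $p_e$ is
$3k$-Lipschitz, and
\begin{equation}\label{eq.lipschitz}
|P_\eps(\xi)-P_\eps(\xi')|\le3k\|\xi-\xi'\|.
\end{equation}
If $e$ is uniformly distributed, then
$\EE|e\cdot z|^4=2|z|^4+|\sum_iz_i^2|^2-2\sum_i|z_i|^4\le3|z|^4$. In other words,
\begin{equation}\label{eq.moment}
\EE\,p_e(z)^2\le3|z|^2.
\end{equation}

The next lemma rests on the fact that, by \eqref{eq.HS}, the operator $a$ is close to an operator of
small rank, so that its range has small covering numbers. Estimates of this type are used by B.~Hayes
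in \cite{Hayes} to bound sofic entropy.

\begin{Lemma}\label{lem.signs}
Let $k\ge1$ and $0<\eta<1$. If $\rho$ is sufficiently small, then for every $\rho$-piece $(Y,\zeta)$
there is a function $\eps:Y\to\{\pm1\}^k$ such that
\begin{enumerate}
\item $P_\eps(h\xi)\le2\|\xi\|+\eta\,|Y|^{1/2}$ for all $\xi\in\ell^2(Y;\CC^k)$ with
$\|\xi\|_\infty\le1$, and
\item $\displaystyle\sum_{i\ne j}\Big(\|h(\eps_i\eps_j\zeta)\|^2
+|\langle\eps_i\zeta,\eps_j\zeta\rangle|^2\Big)\le\eta^2$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Write $n=|Y|$ and $a=\chi_Yh\chi_Y$, so that $n\ge1/(256\rho)$ by \eqref{eq.HS}. Choose the signs
$\eps_i(x)$ independently and uniformly at random. We show that the probability that either condition
fails tends to $0$ with $\rho$, uniformly over all $\rho$-pieces.

We start with (2). For $i\ne j$, the signs $\eps_i(x)\eps_j(x)$, $x\in Y$, are independent and have
mean zero. So
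\[
\EE\|h(\eps_i\eps_j\zeta)\|^2=\sum_x|\zeta(x)|^2\|h\delta_x\|^2\le\rho,\qquad
\EE|\langle\eps_i\zeta,\eps_j\zeta\rangle|^2=\sum_x|\zeta(x)|^4\le\frac{\Lambda_0}n\le256\Lambda_0\rho.
\]
By Markov's inequality, (2) fails with probability at most $k^2(1+256\Lambda_0)\rho/\eta^2$.

For (1), put $\tau=\eta/(21k)$. Choose an operator $b$, of propagation at most some $L$, with
$\|h-b\|\le\tau$, and put $M=2N(L)$. These choices do not depend on $\rho$. Let $\mathcal B$ be the set
of $\xi\in\ell^2(Y;\CC^k)$ with $\|\xi\|_\infty\le1$. Each $\xi\in\mathcal B$ satisfies
$\|\xi\|\le\sqrt n$ and $\|b\xi\|_\infty\le M$.

\claim There is a set $\mathcal N\subset\ell^2(Y;\CC^k)$ of at most $(3/\tau)^{2k\rho n/\tau^2}$
vectors $F$, each with $\|F\|_\infty\le M$, such that for every $\xi\in\mathcal B$ some
$F\in\mathcal N$ satisfies $\|a\xi-F\|\le4\tau\sqrt n$.

Let $Q$ be the spectral projection of $a$ on $\ell^2(Y)$ for the interval $(\tau,1]$. By
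\eqref{eq.HS}, its rank is at most $\rho n/\tau^2$. Thus $Q\mathcal B$ lies in the ball of radius
$\sqrt n$ of a real Hilbert space of dimension at most $2k\rho n/\tau^2$. A comparison of volumes shows
that a maximal $\tau\sqrt n$-separated subset of $Q\mathcal B$ has at most
$(3/\tau)^{2k\rho n/\tau^2}$ points. Choose a preimage $\xi'\in\mathcal B$ of each of these points, and
let $\mathcal N$ consist of the vectors $\chi_Yb\xi'$. Given $\xi\in\mathcal B$, one of the $\xi'$
satisfies $\|Q(\xi-\xi')\|\le\tau\sqrt n$, and then
\[
\|a\xi-\chi_Yb\xi'\|\le\|aQ(\xi-\xi')\|+\|a(1-Q)(\xi-\xi')\|+\|\chi_Y(h-b)\xi'\|
\le(\tau+2\tau+\tau)\sqrt n.
\]
This proves the claim.

\medskip
For a fixed $F\in\mathcal N$, the random variable $P_\eps(F)^2$ is a sum of $n$ independent terms with
values in $[0,(kM)^2]$. By \eqref{eq.moment}, its mean is at most $3\|F\|^2$. By Hoeffding's inequality
\cite{Hoeffding}, the estimate
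\begin{equation}\label{eq.net}
P_\eps(F)^2\le3\|F\|^2+\tau^2n
\end{equation}
fails with probability at most $\exp(-2\tau^4n/(kM)^4)$. So the probability that it fails for some
$F\in\mathcal N$ is at most
\[
\exp\left(-2n\Big(\frac{\tau^4}{(kM)^4}-\frac{k\rho}{\tau^2}\log\frac3\tau\Big)\right),
\]
which tends to $0$ with $\rho$, because $n\ge1/(256\rho)$.

Suppose finally that \eqref{eq.net} holds for all $F\in\mathcal N$. Let $\xi\in\mathcal B$, and take $F$
as in the claim. Then $\|F\|\le\|\xi\|+4\tau\sqrt n$, and \eqref{eq.lipschitz} gives
\[
P_\eps(h\xi)=P_\eps(a\xi)\le2\|F\|+\tau\sqrt n+12k\tau\sqrt n\le2\|\xi\|+21k\tau\sqrt n .
\]
This is (1).
\end{proof}

Condition (1) says nothing useful about vectors which live on a small proportion of $Y$. The following
model shows that random signs can indeed behave badly on such vectors.

\begin{Example}\label{ex.deletion}
Suppose that $Y$ is divided into blocks of size $l$, and that $\chi_Yh\chi_Y$ averages over each block.
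If the number of blocks is much larger than $2^{kl}$, then a random $\eps$ is very likely to take a
constant value $e$ on one of them. The vector $\xi$ which equals $e$ on that block and $0$ elsewhere has
$P_\eps(h\xi)=k\|\xi\|$.
\end{Example}

The remedy is to delete the places where this happens. The same principle is used to regularize sparse
random graphs (see \cite{FO,LLV}), where the quantity to be bounded is the norm of a linear operator.
In our nonlinear situation we combine a maximality argument with Lemma~\ref{lem.testing}.

\begin{Proposition}\label{prop.row}
For every $k\ge1$ and every finite set $S\subset X$, there are a finite set $Y\subset X\setminus S$ and
operators $R:\ell^2(Y;\CC^k)\to\ell^2(Y)$ and $V:\CC^k\to\ell^2(Y)$ such that
\begin{enumerate}
\item $\|R\|\le3$, and $\omega_R(r)\le3\,\omega_h(r)^{1/2}$ for all $r\ge0$;
\item $\|V\|^2\le2$;
\item $\re\tr\big(u^*\,V^*R(1\otimes u)R^*V\big)\ge2^{-9}$ for every unitary $u\in M_k$.
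\end{enumerate}
\end{Proposition}

\begin{proof}
We make our choices in the following order. Put $\delta=2^{-11}$. Choose an operator $b$, of propagation
at most some $L$, with $\|h-b\|\le1/(3k)$. Let $\Lambda=12k^2N(L)^3$, which is the constant of
Lemma~\ref{lem.testing} for $\gamma=4$. Choose $0<\eta\le\delta$ so that
\begin{equation}\label{eq.eta}
\Lambda_0\,N(2L)\,\Lambda\,\eta^2\le\delta^2 .
\end{equation}
Finally, use Lemmas~\ref{lem.pieces} and~\ref{lem.signs} to choose $\rho$, a $\rho$-piece $(Y,\zeta)$
with $Y\cap S=\emptyset$, and a function $\eps$ which satisfies both conclusions of
Lemma~\ref{lem.signs}. By \eqref{eq.lipschitz},
\begin{equation}\label{eq.swap}
|P_\eps(b\xi)-P_\eps(h\xi)|\le\|\xi\|\qquad\text{for all }\xi\in\ell^2(X;\CC^k).
\end{equation}

\claim There is a set $\Omega\subset Y$ such that $\|\zeta-\chi_\Omega\zeta\|\le\delta$ and
\begin{equation}\label{eq.key}
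P_\eps(h\xi)\le9\|\xi\|\qquad\text{for all }\xi\in\ell^2(\Omega;\CC^k).
\end{equation}

Call $\xi\in\ell^2(Y;\CC^k)$ \emph{bad} if it is $\Lambda$-flat and $P_\eps(b\xi)>4\|\xi\|$. A bad vector
is nonzero, and its positive multiples are bad. Since $Y$ is finite, there is a maximal family
$\xi_1,\dots,\xi_l$ (possibly empty) of bad vectors whose supports are pairwise $2L$-apart. Normalize
them so that $\|\xi_i\|_\infty=1$, and let $\xi_*=\sum_i\xi_i$. Then $\|\xi_*\|_\infty\le1$, and the
vectors $b\xi_i$ have disjoint supports. So by \eqref{eq.swap} and Lemma~\ref{lem.signs}(1),
\[
4\|\xi_*\|\le\Big(\sum_iP_\eps(b\xi_i)^2\Big)^{1/2}=P_\eps(b\xi_*)\le3\|\xi_*\|+\eta|Y|^{1/2}.
\]
Hence $\|\xi_*\|^2\le\eta^2|Y|$. As each $\xi_i$ is $\Lambda$-flat, it follows that
$|\supp\xi_*|\le\Lambda\eta^2|Y|$.

Let $\Omega$ be the set of points of $Y$ which are at distance greater than $2L$ from every point of
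$\supp\xi_*$. Then $|Y\setminus\Omega|\le N(2L)\Lambda\eta^2|Y|$, and so
$\|\zeta-\chi_\Omega\zeta\|\le\delta$ by \eqref{eq.piece} and \eqref{eq.eta}. By maximality, no bad
vector is supported in $\Omega$. Apply Lemma~\ref{lem.testing} with $p_x=p_{\eps(x)}$ for $x\in Y$ and
$p_x=0$ for $x\notin Y$. We get $P_\eps(b\xi)\le8\|\xi\|$ for all $\xi\in\ell^2(\Omega;\CC^k)$. Together
with \eqref{eq.swap}, this proves the claim.

\medskip
We now define, for $x\in Y$ and for the standard basis $e_1,\dots,e_k$ of $\CC^k$,
\[
(R\xi)(x)=\eps(x)\cdot(h\chi_\Omega\xi)(x),\qquad Ve_i=\eps_i\zeta .
\]
To verify (1), let $B,C\subset X$ and $\xi\in\ell^2(Y;\CC^k)$, and put $F=h\chi_{\Omega\cap C}\xi$. By
the definition of $p_e$, the Cauchy--Schwarz inequality and \eqref{eq.key},
\[
\|\chi_BR\chi_C\xi\|^2=\sum_{x\in B\cap Y}p_{\eps(x)}(F(x))\,|F(x)|
\le P_\eps(F)\,\|\chi_BF\|\le9\,\|\chi_Bh\chi_C\|\,\|\xi\|^2 .
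\]
Taking $B=C=X$ gives $\|R\|\le3$. Taking $B$ and $C$ to be $r$-apart gives the bound on $\omega_R$.

For (2), note that $V^*V$ has ones on the diagonal. By Lemma~\ref{lem.signs}(2), its off-diagonal part
has Hilbert--Schmidt norm at most $\eta\le1$.

For (3), the adjoint of $R$ is given by $R^*f=\sum_j\chi_\Omega h(\eps_jf)\otimes e_j$. Writing
$\theta=\chi_\Omega h\zeta$, we obtain
\[
R^*Ve_i=\theta\otimes e_i+\sum_{j\ne i}\chi_\Omega h(\eps_i\eps_j\zeta)\otimes e_j .
\]
Thus $R^*V=J+E$, where $Jz=\theta\otimes z$, and $\|E\|\le\|E\|_{HS}\le\delta$ by
Lemma~\ref{lem.signs}(2). We also have
\[
1\ge\|\theta\|\ge|\langle\theta,\zeta\rangle|=|\langle h\zeta,\chi_\Omega\zeta\rangle|
\ge\tfrac1{16}-\delta .
\]
Since $J^*(1\otimes u)J=\|\theta\|^2u$, the matrix $V^*R(1\otimes u)R^*V$ is within
$2\delta+\delta^2\le3\delta$ of $\|\theta\|^2u$. So the left side of (3) is at least
$(\frac1{16}-\delta)^2-3\delta\ge2^{-8}-4\delta=2^{-9}$.
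\end{proof}

\begin{Remark}
The constants $L$, $\Lambda$, $\eta$ and $\rho$ in this proof all depend on $k$, but they only affect how
far out in $X$ we must go to find $Y$. The bounds in (1)--(3) are independent of $k$. Condition (1) will
make an infinite direct sum quasi-local, and conditions (2) and (3) will let us recover each unitary
from that sum.
\end{Remark}

\begin{Theorem}\label{thm.large}
Suppose that $X$ does not have property A. There are completely positive contractions
$\varphi_k:B(\ell^2(X))\to M_k$ such that, for every sequence of unitaries $u_k\in M_k$, some operator
$T\in\Cql(X)$ satisfies an estimate of the form \eqref{eq.rate} and
\[
\re\tr\big(u_k^*\varphi_k(T)\big)\ge2^{-10}\qquad\text{for all }k\ge1 .
\]
In particular, $\Cql(X)$ is not matricially small.
\end{Theorem}

\begin{proof}
Apply Proposition~\ref{prop.row} for $k=1,2,\dots$ in turn, to get pairwise disjoint finite sets $Y_k$
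and operators $R_k$ and $V_k$. Put $\varphi_k=\frac12V_k^*(\cdot)V_k$. Given the unitaries $u_k$, let
\[
T_k=R_k(1\otimes u_k)R_k^*\in B(\ell^2(Y_k)),\qquad T=\bigoplus_kT_k .
\]
Then $\|T\|\le9$ and $\varphi_k(T)=\varphi_k(T_k)$, so the lower bound follows from
Proposition~\ref{prop.row}(3).

Let $B$ and $C$ be $2r$-apart, and let $D$ be the set of points within distance $r$ of some point of $B$.
Then $B$ and $X\setminus D$ are $r$-apart, and so are $D$ and $C$. Since $1\otimes u_k$ commutes with
$\chi_D$,
\[
\|\chi_BT_k\chi_C\|\le\|\chi_BR_k\chi_{X\setminus D}\|\,\|R_k\|+\|R_k\|\,\|\chi_DR_k^*\chi_C\|
\le18\,\omega_h(r)^{1/2}.
\]
The operator $\chi_BT\chi_C$ is the direct sum of the operators $\chi_BT_k\chi_C$. Therefore
$\omega_T(2r)\le18\,\omega_h(r)^{1/2}$. By Lemma~\ref{lem.ghost}, $T$ satisfies \eqref{eq.rate} for
suitable constants, and in particular it is quasi-local.
\end{proof}

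\begin{proof}[Proof of Theorem~\ref{thmA}]
The implication (1)$\Rightarrow$(2) is Fact~\ref{fact.known}(2), and (2)$\Rightarrow$(3) follows from
Fact~\ref{fact.known}(1). If (3) holds, then $\Cql(X)$ is matricially small by Theorem~\ref{thmB}, and so
$X$ has property A by Theorem~\ref{thm.large}.

Now suppose that $X$ does not have property A, and let the $\varphi_k$ be as in Theorem~\ref{thm.large}.
By Theorem~\ref{thmB} and Fact~\ref{fact.known}(1), there are unitaries $u_k$ with
$\tr(u_k^*\varphi_k(a))\to0$ for all $a\in\Cu(X)$. The operator $T$ which Theorem~\ref{thm.large}
associates with these unitaries satisfies \eqref{eq.rate}, and its distance from $\Cu(X)$ is at least
$2^{-10}$.
\end{proof}

We do not know whether the bound \eqref{eq.rate} can be improved to exponential decay for every space
without property A.

\section{Exactness of Groups and Other Applications}\label{sec.applications}

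A countable group $\Gamma$ carries a proper right invariant metric. This metric has bounded geometry, and
the notion of quasi-locality does not depend on its choice.

\begin{proof}[Proof of Theorem~\ref{thm.groups}]
The algebra $\Cu(\Gamma)$ is $\ell^\infty(\Gamma)\rtimes_r\Gamma$ in its natural representation on
$\ell^2(\Gamma)$, and $\Gamma$ is exact if and only if it has property A (see \cite[Chapter 5]{BO} for
both facts). Now apply Theorem~\ref{thmA}.
\end{proof}

Condition (3) of Theorem~\ref{thmA} depends only on the isomorphism class of $\Cql(X)$. Combining it with
Fact~\ref{fact.known}(1), we see that the failure of Roe's criterion cannot be repaired by a change of
space.

\begin{Corollary}
Let $X$ be a metric space with bounded geometry. Then $\Cql(X)$ embeds into the uniform Roe algebra of
some metric space with bounded geometry if and only if $X$ has property A.
\end{Corollary}

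Recall that a bounded function $f$ on $X$ is a \textbf{Higson function} if, for every $r$, the oscillation
of $f$ on the $r$-ball about $x$ tends to $0$ as $x\to\infty$. By \cite[Theorem 2.8]{ST}, an operator on
$\ell^2(X)$ is quasi-local if and only if its commutator with every Higson function is compact. This gives
another form of Theorem~\ref{thmA}.

\begin{Corollary}
Let $X$ be a metric space with bounded geometry. Then $\Cu(X)$ is the commutant of the Higson functions
modulo the compact operators if and only if $X$ has property A.
\end{Corollary}

Finally, we allow coefficients. An operator $T$ on $\ell^2(X;\mathcal H)$ is \textbf{locally compact} if
$\chi_BT$ and $T\chi_B$ are compact for every finite set $B$. Propagation and quasi-locality are defined
as before. The infinite dimensional case of the next statement is the result of Fu, Li and Zhang
\cite{FLZ} mentioned in the introduction.

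\begin{Corollary}
Let $X$ be a metric space with bounded geometry and without property A, and let $\mathcal H$ be any
nonzero Hilbert space. There is a locally compact, quasi-local operator on $\ell^2(X;\mathcal H)$ which is
not a norm limit of operators of finite propagation.
\end{Corollary}

\begin{proof}
Take $T\in\Cql(X)\setminus\Cu(X)$ and a rank one projection $p$ on $\mathcal H$. The operator $T\otimes p$
is locally compact and quasi-local. Compression by $1\otimes p$ does not increase propagation, so finite
propagation approximations of $T\otimes p$ would yield such approximations of $T$.
\end{proof}

\end{document}
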